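\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\tN}{\widetilde N}
\newcommand{\BB}{\mathbf B}
\newcommand{\ff}{\mathbf f}
\newcommand{\UU}{\mathbf U}
\newcommand{\Um}{\mathbf U^-}
\newcommand{\Fr}{\mathsf F}
\newcommand{\g}{\mathfrak g}
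\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\intg}[1]{{}_{\bbA}{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}

\begin{document}

\title[Canonical bases for arbitrary Borel subalgebras]
{Canonical bases for quantum $\gl(m|n)$ and $\osp(m|2n)$
with an arbitrary Borel subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a canonical basis for the negative half $\Um$ of the quantum
enveloping algebra of $\gl(m|n)$ or $\osp(m|2n)$, for every choice of simple
roots. To do so, we cut the Dynkin diagram at its isotropic nodes and show that
$\Um$ is a tensor product, over Hecke algebras, of pieces of ordinary quantum
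groups with parameters $q$ and $-q^{-1}$. The basis consists of those products
of Lusztig--Kashiwara basis elements which survive in the crystal limit. It is
bar-invariant and compatible with all Levi subalgebras. For super Cartan data
without a change of sign, including the distinguished data of $F(4)$ and $G(3)$,
the same construction gives an almost orthonormal integral basis, which is
positive in symmetric type. We finish with some examples in rank three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\addtocontents{toc}{\protect\setcounter{tocdepth}{0}}

\subsection{}
The canonical basis of Lusztig and Kashiwara \cite{Lus1,Kas} is attached to a
Cartan datum with no further choices. It restricts to the canonical basis of
each Levi subalgebra, it descends to highest weight modules, and in symmetric
type its structure constants are positive. For the quantum enveloping algebras
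of Lie superalgebras \cite{Yam}, there is a general theory of canonical bases
when no root is isotropic \cite{CHW1}.

Much less is known in the presence of isotropic roots. Crystal bases were
constructed for polynomial modules and Kac modules of $\gl(m|n)$ in
\cite{BKK,Kwo}. Canonical bases of the half quantum enveloping algebra $\Um$
were found in \cite{CHW2} for the standard simple systems of $\gl(m|1)$ and
$\osp(2|2n)$. Clark \cite{Cla} proved that the basis for $\gl(m|1)$ is a global
crystal basis and is independent of the PBW basis used to define it. For
standard $\gl(m|n)$, the bar-invariant bases of \cite{CHW2,DG} do depend on a
PBW basis. More recently, Jang, Kwon and Uruno \cite{JKU1,JKU2} constructed
crystal bases of $\Um$ in the general linear and orthosymplectic types, for
simple systems with one isotropic root. On the categorical side, standard
$\gl(m|1)$ is treated in \cite{KS}. Yang \cite{Yan} has realized Schur
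superalgebras by convolution, and announces a categorification of quantum
$\gl(m|n)$ joint with L.~Luo and R.~Yang.

\subsection{}
A Lie superalgebra has many non-conjugate Borel subalgebras, and they give
different algebras $\Um$. Clark asked for canonical bases for the non-standard
Borel subalgebras, and for a construction which is uniform across types
\cite[\S1.4]{Cla}. He also identified the obstacle, which he calls
\emph{chirality}: the invariant form changes sign across an isotropic node. On
one side of such a node, PBW bases and bilinear forms behave well at $q=0$. On
the other side they behave well at $q=\infty$. Hence neither triangularity nor
almost orthogonality can be imposed on all of $\Um$ \cite[Example 2.7]{Cla}. For
a general Borel subalgebra the sign may change at every node. Moreover, the
defining relations of $\Um$ include higher Serre relations which vary with the
diagram \cite[\S2.4]{CHW2}.

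\subsection{}
In this paper we solve these problems for all simple systems in the infinite
families. We normalize the signs in $\Um$ as in \S\ref{ss:Um}; in the usual
normalization our basis becomes a signed basis. The ground field is $\Q(v)$,
where $v$ is one of $q$ and $-q^{-1}$, or a square root of one of these in
type~$B$. We write $\cA$ for the ring of rational functions regular at $v=0$.

\begin{thma}
Let $\g$ be $\gl(m|n)$ or $\osp(m|2n)$, with any system of simple roots. Then
$\Um$ has a homogeneous basis $\cB$, defined without further choices, with the
following properties.
\begin{enumerate}
\item The elements of $\cB$ are bar-invariant and lie in the integral form. The
anti-involution fixing the generators $F_i$ permutes them up to signs.
\item For each set $J$ of simple roots, $\cB$ restricts to the canonical basis
of the subalgebra $\Um_J$ generated by the $F_i$, $i\in J$. If $J$ has no
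isotropic root, this is the Lusztig--Kashiwara basis. For standard $\gl(m|1)$,
it is the basis of \cite{Cla}.
\item If $i$ is not isotropic, then $F_i^a\Um$ and $\Um F_i^a$ are spanned by
subsets of $\cB$. Left and right multiplication by $F_i^{(a)}$ have Laurent
polynomial matrix entries, which are positive in types $A$ and $D$.
\item The lattice $\cL=\cA\cB$, and the image of $\pm\cB\cup\{0\}$ in
$\cL/v\cL$, are stable under the Kashiwara operators $\tf_i$ for all $i$ and
$\te_i$ for non-isotropic $i$.
\end{enumerate}
\end{thma}

By (3), $\cB$ induces a basis of each quotient $\Um/\sum_i\Um F_i^{n_i+1}$,
where $i$ runs over a set of non-isotropic nodes. These quotients include the
parabolic Verma modules for even Levi subalgebras, and in particular the
finite-dimensional Kac modules of $\gl(m|n)$ and $\osp(2|2n)$.

The proof separates the two chiralities. We cut each isotropic node in half and
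collect the pieces of each sign. This produces two algebras $N^+$ and $N^-$,
whose weight spaces are weight spaces of parabolic Verma modules for
\emph{ordinary} quantum groups. They therefore have canonical bases $B^+$ and
$B^-$. Each cut gives an action of a Hecke algebra on both sides, and we use
these actions to form a tensor product $G=N^+\otimes_HN^-$. The construction
applies to the data of Theorem A, and also to every symmetrizable super Cartan
datum whose odd nodes are the isotropic ones (Example \ref{ex:general}).

\begin{thmb}
For any of these data, let $\tB=\{b\otimes b'\mid b\in B^+,\ b'\in B^-\}\subset G$
and $\cL=\cA\tB$. Then
\[\cB=\tB\setminus v\cL\]
is a basis of the algebra $G$, and $\Um$ is a subquotient of $G$. For every
simple system of $\gl(m|n)$ or $\osp(m|2n)$ we have $\Um=G$, and $\tB$ spans the
integral form of $\Um$.
\end{thmb}

Chirality is what makes this work. Each element of $B^\pm$ has a shape, which is
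a tuple of partitions, and it lies in the sum of the isotypic components which
dominate its shape. Passing from $q$ to $-q^{-1}$ transposes partitions, so the
two filtrations are opposite. A product of two elements of transposed shapes
therefore lies in a single isotypic component. The Kazhdan--Lusztig inversion
formula then shows that the nonzero products of this kind form a basis.

Call a datum \emph{definite} if, for one choice of the sign of the form, we have
$(\alpha_i,\alpha_i)\geq0\geq(\alpha_i,\alpha_j)$ for all $i\neq j$. Examples
are the distinguished data of $\gl(m|1)$, $\osp(2|2n)$, $\osp(m|2)$, $F(4)$,
$G(3)$ and $D(2,1;\alpha)$ with $\alpha\in\Q_{>0}$.

\begin{thmc}
For a definite datum, $\Um=G$ and $\cB$ is an almost orthonormal basis of the
integral form. The subspaces $F_i^a\Um$ and $\Um F_i^a$ are spanned by subsets
of $\cB$ for all $i$. If $(\alpha_i,\alpha_i)\in\{0,2\}$ for all $i$, then all
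structure constants of $\cB$ lie in $\N[v,v^{-1}]$.
\end{thmc}

Thus the basis of \cite{Cla} is positive. Theorem C is sharp in type $A$: for a
datum which is not definite, no homogeneous basis is compatible with all the
subspaces $F_i\Um$ and $\Um F_i$ (Proposition \ref{prop:sharp}).

Several ingredients come from elsewhere. The parameters $q$ and $-q^{-1}$ are
those of the generalized quantum groups of \cite{KOS}. Attaching a tail of type
$A$ and transposing partitions is the mechanism of super duality
\cite{CW,CKW}. Projections of canonical bases to isotypic components were
studied by Blasiak \cite{Bla}. The idea of discarding the members of a spanning
set which vanish modulo $q$ was suggested for atypical modules in
\cite[Remark 5.8]{Cla}.

\subsection{}
Some natural questions are not settled here. For the remaining simple systems of
the exceptional superalgebras, and in affine type, Theorem B gives a basis of
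$G$, and we do not claim that it induces one on $\Um$. We also do not treat
atypical simple modules or the idempotented form. It would be interesting to
compare $\cB$ with the geometry of \cite{Yan}.

\subsection{}
In Section \ref{sec:prelim}, we fix conventions, recall the non-super theory, and
prove the results we need on tensor products over Hecke algebras.

In Section \ref{sec:marked}, we define the algebra attached to one side of the
cuts and construct its canonical basis.

In Section \ref{sec:amalgam}, we glue the two sides and prove Theorems A, B
and C.

In Section \ref{sec:examples}, we work out three examples.

\addtocontents{toc}{\protect\setcounter{tocdepth}{2}}
\section{Quantum supergroups of classical type}\label{sec:prelim}

\subsection{The root data}\label{ss:root}
Let $\g$ be $\gl(m|n)$ or $\osp(m|2n)$. Up to automorphisms of $\g$, a simple
system $\{\alpha_i\mid i\in I\}$ is given by a sequence of coordinates
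$\ep_1,\dots,\ep_\ell$, each even or odd, with
$(\ep_a,\ep_b)=(-1)^{p(\ep_a)}\delta_{ab}$; see \cite[\S1.3]{CW}. For $\gl(m|n)$
(type $A$), the simple roots are $\alpha_a=\ep_a-\ep_{a+1}$ with $a<\ell$. For
$\osp(m|2n)$ there is one more, namely
\[
\alpha_\ell=\begin{cases}
\ep_\ell&\text{if $m$ is odd (type $B$),}\\
2\ep_\ell&\text{if $m$ is even and $\ep_\ell$ is odd (type $C$),}\\
\ep_{\ell-1}+\ep_\ell&\text{if $m$ is even and $\ep_\ell$ is even (type $D$).}
\end{cases}
\]
We call these the \emph{classical data}, and write
$\alpha_i=\sum_a\alpha_{ia}\ep_a$.

Put $q_a=q$ if $\ep_a$ is even and $q_a=-q^{-1}$ if $\ep_a$ is odd. In types
$B,C,D$ let $t=q_\ell$. In type $A$ let $t$ be either of $q$ and $-q^{-1}$. Let
$c=2$ in type $B$ and $c=1$ otherwise, and write $t=v^c$. We work over $\Q(v)$,
with the subrings $\bbA=\Z[v,v^{-1}]$ and $\cA$ and the involution
$\ov v=v^{-1}$.

\subsection{The half quantum enveloping algebra}\label{ss:Um}
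For a set $I$, let $\Fr(I)$ be the free algebra on $I$. It has a basis of words,
and we write $|x|\in\N[I]$ for the weight of a homogeneous element. Let
$\chi=(\chi_{ij})$ be a symmetric matrix with entries in $\pm v^{\Z}$. A
\emph{matching} from a word $w$ to a word $w'$ is a bijection $\pi$ between
their positions with $w'_{\pi(a)}=w_a$. Its \emph{crossings} are the pairs $a<b$
with $\pi(a)>\pi(b)$, and its \emph{value} is the product of $\chi_{w_aw_b}$
over its crossings. Let $(w,w')$ be the sum of the values of all matchings.

The radical of this symmetric form is an ideal, and we denote the quotient by
$\ff(\chi)$. It has a bar involution fixing all words, and a linear
anti-involution $\tau$ reversing them. The adjoints $e_i$ and $e_i^\tau$ of left
and right multiplication by $i$ are skew derivations, and
$e_ie_j^\tau=e_j^\tau e_i$. We put $\bar e_i(x)=\ov{e_i(\ov x)}$.

By definition, the negative half of the quantum supergroup is $\ff(\chi^s)$,
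where $\chi^s_{ij}=(-1)^{p(i)p(j)}q^{-(\alpha_i,\alpha_j)}$; see \cite{Yam} and
\cite[\S\S2.2--2.3]{CHW2}. The off-diagonal signs in $\chi^s$ are inessential.

\begin{lem}\label{lem:signs}
Suppose $\chi_{ij}=\eta_{ij}\chi^s_{ij}$ with $\eta_{ij}=\eta_{ji}=\pm1$ and
$\eta_{ii}=1$. There is an isometry $\ff(\chi^s)\to\ff(\chi)$ sending each word
to plus or minus itself. It respects products and $\tau$ up to signs depending
only on weights.
\end{lem}

\begin{proof}
Order $I$, and let $\eta(w)$ be the product of $\eta_{w_aw_b}$ over all $a<b$
with $w_a>w_b$. The product of the $\eta_{ij}$ over the crossings of any
matching from $w$ to $w'$ is $\eta(w)\eta(w')$. Hence $w\mapsto\eta(w)w$ is an
isometry. The signs $\eta(ww')\eta(w)\eta(w')$ and $\eta(w)\eta(\tau w)$ depend
only on weights.
\end{proof}

For a classical datum we may therefore take $\Um=\ff(\chi)$, with generators
$F_i$, where
\begin{equation}\label{eq:chi}
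\chi_{ij}=\prod_{a=1}^{\ell}q_a^{-\alpha_{ia}\alpha_{ja}}.
\end{equation}
For non-isotropic $i$, put $v_i=q_a$, $v$ or $t^2$ according as $\alpha_i$ is
$\ep_a\pm\ep_{a+1}$, $\ep_\ell$ or $2\ep_\ell$. Then $\chi_{ii}=v_i^{-2}$, and
we set $F_i^{(a)}=F_i^a/[a]_{v_i}!$. The integral form $\intg{\Um}$ is the
$\bbA$-algebra generated by these divided powers and the isotropic $F_i$.
Positivity in Theorem A(3) means membership in $\N[v_i,v_i^{-1}]$.

\subsection{Canonical bases in the non-super case}\label{ss:ordinary}
For a Cartan datum $(J,\cdot)$ in the sense of \cite[1.1.1]{Lus2}, the matrix
$(v^{-i\cdot j})$ gives Lusztig's algebra $\ff$, with generators $\theta_i$ and
Kashiwara's bilinear form. Its canonical basis $\BB$ has the following
properties; see \cite{Kas} and \cite[Chapter 14]{Lus2}.
\begin{enumerate}
\item[(F1)] $\BB$ is a bar-invariant $\bbA$-basis of $\intg{\ff}$. It is
\emph{almost orthonormal}, that is, $(b,b')\in\delta_{bb'}+v\cA$. The Kashiwara
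operators preserve $L(\infty)=\cA\BB$, and they preserve $\BB\cup\{0\}$ modulo
$vL(\infty)$.
\item[(F2)] The subspaces $\theta_i^a\ff$ and $\ff\theta_i^a$ are spanned by
subsets of $\BB$.
\item[(F3)] The canonical basis of a subdatum is a subset of $\BB$. For an
orthogonal union of data, $\ff$ and $\BB$ are tensor products.
\item[(F4)] If $i\cdot i=2c$ for all $i$, the structure constants of $\BB$ lie
in $\N[v^c,v^{-c}]$.
\end{enumerate}

\begin{lem}\label{lem:ao}
Let $B$ be an almost orthonormal basis of a finite-dimensional space.
\begin{enumerate}
\item The form is anisotropic.
\item The orthogonal projection of $b\in B$ to the span of a subset of
$B\setminus\{b\}$ lies in $v\cA B$.
\item If $x=\sum c_bb$ with $c_b=\ov{c_b}\in\bbA$ and $(x,x)\in1+v\cA$, then
$x\in\pm B$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in v^h(\sum a_bb+v\cA B)$ with $a_b\in\Q$, then
$(x,x)\in v^{2h}(\sum a_b^2+v\cA)$. This gives (1) and (3). Part (2) holds
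because the Gram matrix is the identity modulo $v$.
\end{proof}

\subsection{Hecke algebras and cells}\label{ss:hecke}
Let $H_d$ be the Hecke algebra of $\fS_d$, with generators $T_a$, standard basis
$T_\sigma$, and quadratic relation
\[(T_a-t^{-1})(T_a+t)=0.\]
\emph{This relation is unchanged by the substitution $t\mapsto-t^{-1}$.} We use
the anti-involution $*$ fixing each $T_a$, and the bar involution fixing each
$T_a+t$. Fix $d_1,\dots,d_r$, and let $W=\prod_k\fS_{d_k}$ and
$H=\bigotimes_kH_{d_k}$. For left $H$-modules $X$ and $Y$, we write
$X\otimes_HY$ for the quotient of $X\otimes Y$ by the relations
$hx\otimes y=x\otimes h^*y$.

A \emph{shape} is a tuple $\la$ of partitions of $d_1,\dots,d_r$. Shapes are
ordered by dominance in each component, and transposition $\la\mapsto\la^\top$
reverses this order. Let $V(\la)$ be the simple module of
$\bigotimes_k\UU_t(\fsl_{d_k})$ with highest weight $\la$, and let $Z_\la$ be its
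zero weight space, with its canonical basis. By quantum Schur--Weyl duality, the
operators $T_a=F_aE_a-t$ make $Z_\la$ the Specht module of shape $\la$. The
algebra $H$ is split semisimple, and the $Z_\la$ are its simple modules. Each is
self-dual with respect to $*$, so $\dim Z_\la\otimes_HZ_\mu=\delta_{\la\mu}$. A
dagger will denote the result of substituting $-t^{-1}$ for $t$. This
substitution negates contents in the seminormal form, so
$Z_\mu^\dagger\cong Z_{\mu^\top}$.

\begin{lem}\label{lem:casimir}
The kernel of $\Omega=\sum_{\sigma\in W}T_\sigma\otimes T_\sigma$ on
$X\otimes Y$ is the kernel of the projection to $X\otimes_HY$.
\end{lem}

\begin{proof}
Grouping $\sigma$ with $\sigma\cdot(a,a+1)$ shows that
$\Omega(T_a\otimes1)=\Omega(1\otimes T_a)$. So $\Omega$ factors through
$X\otimes_HY$. By semisimplicity, it remains to see that $\Omega\neq0$ on
$Z_\la\otimes Z_\la$. Its trace there is
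$\sum_\sigma\operatorname{tr}(T_\sigma,Z_\la)^2$, which equals $|W|$ at $t=1$.
\end{proof}

Let $M$ be a finite-dimensional based module \cite[27.1.2]{Lus2} whose simple
constituents are among the $V(\la)$. Let $X$ be its zero weight space, with its
distinguished basis $B$. We call such a pair $(X,B)$ a \emph{based $H$-module}.
Write $X[\la]$ for the $Z_\la$-isotypic component. By
\cite[27.1.7, 27.1.8, 27.2.1]{Lus2}, each $b\in B$ has a shape $\la(b)$ such that
the following hold, where $b^\circ$ is the component of $b$ in $X[\la(b)]$.
\begin{enumerate}
\item[(C1)] The space $\bigoplus_{\mu\geq\la}X[\mu]$ is spanned by the $b$ with
$\la(b)\geq\la$.
\item[(C2)] $X[\la]$ is a direct sum of copies of $Z_\la$, in such a way that
$b\mapsto b^\circ$ is a bijection from the elements of shape $\la$ to the union
of their canonical bases.
\end{enumerate}
The subsets of $B$ corresponding to these copies are the \emph{cells}. The bar
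involution of $M$ preserves isotypic components, so each $b^\circ$ is
bar-invariant.

\begin{prop}\label{prop:cells}
Let $(X,B)$ and $(Y,B')$ be based $H$-modules. The following hold in
$X\otimes_HY^\dagger$, for $b\in B$ and $b'\in B'$.
\begin{enumerate}
\item We have $b\otimes b'=0$ unless $\la(b)\leq\la(b')^\top$. If
$\la(b)=\la(b')^\top$, then $b\otimes b'=b^\circ\otimes b'^\circ$.
\item The set of nonzero vectors of the form $b^\circ\otimes b'^\circ$ is a
basis. It has one element for each pair of cells of transposed shapes.
\end{enumerate}
\end{prop}

\begin{proof}
We have $X\otimes_HY^\dagger=\bigoplus_\mu X[\mu]\otimes_HY[\mu^\top]^\dagger$.
By (C1), the $\mu$-component of $b\otimes b'$ vanishes unless
$\la(b)\leq\mu\leq\la(b')^\top$. This proves (1).

By (C2), part (2) amounts to the following claim: in the line
$Z_\la\otimes_HZ_{\la^\top}^\dagger$, all nonzero products of canonical basis
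elements are equal. We may assume $H=H_d$. Let
$C_x\in T_x+\sum_{y<x}t\Z[t]T_y$ be the Kazhdan--Lusztig basis. Then
$(H,\{C_x\})$ is a based $H$-module, since it is the zero weight space of the
$d$-th tensor power of the vector representation; see \cite[27.3]{Lus2} and
\cite{FKK}. The module $H^\dagger$ is again $H$, with the bar-invariant basis
$C_x^\dagger\in T_x+\sum_{y<x}t^{-1}\Z[t^{-1}]T_y$.

Let $\{h,h'\}$ be the coefficient of $T_{w_0}$ in $h^*h'$, where $w_0$ is the
longest element. This defines a linear form on $H\otimes_HH^\dagger$, and
\begin{equation}\label{eq:inversion}
\{C_x,C_y^\dagger\}=\delta_{y,xw_0}.
\end{equation}
This is the inversion formula of \cite[Theorem 3.1]{KL}; we recall the argument
to fix the signs. Since $T_{w_0}T_x^{-1}=T_{w_0x^{-1}}$, we have
$\{\ov{T_x},T_y\}=\delta_{y,xw_0}$. Writing $C_x=\ov{C_x}$ shows that the left
side of \eqref{eq:inversion} lies in $\delta_{y,xw_0}+t^{-1}\Z[t^{-1}]$. It is
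also bar-invariant, because taking the coefficient of $T_{w_0}$ commutes with
the bar involution. This gives \eqref{eq:inversion}.

In particular the pairing is perfect. As $H[\la]\neq0$, our linear form is
nonzero on one of the lines $Z_\la\otimes_HZ_{\la^\top}^\dagger$ supplied by
(C2). By (1) and \eqref{eq:inversion}, it takes only the values $0$ and $1$ on
products of canonical basis elements in that line. The claim follows.
\end{proof}

\section{Marked Cartan data}\label{sec:marked}

\subsection{Perspective}
By \eqref{eq:chi}, the value of a matching is a product of two factors, one from
the even coordinates and one from the odd coordinates. Only the isotropic
letters contribute to both. If we prescribe the permutation of the isotropic
letters, then the sum over all matchings factors as well. In this section we
study one factor. The main point is that, as a function of the permutation, it
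is a matrix coefficient of a based $H$-module.

\subsection{The algebra $N$}

\begin{dfn}
A \emph{marked Cartan datum} is a Cartan datum $(\Ga,\cdot)$, together with an
integer $c\geq1$ and disjoint nonempty subsets $\Ga_1,\dots,\Ga_r$, such that
$i\cdot i=2c$ for $i\in\bigcup_k\Ga_k$. The $\Ga_k$ are the \emph{gates}, and
the other nodes are \emph{inner}. The datum is \emph{symmetric} if $i\cdot i=2c$
for all $i\in\Ga$.
\end{dfn}

Put $t=v^c$. We compute values of matchings using the matrix
\begin{equation}\label{eq:chiGamma}
\chi^\Ga_{ij}=\begin{cases}
t\,v^{-i\cdot j}&\text{if $i$ and $j$ lie in the same gate,}\\
v^{-i\cdot j}&\text{otherwise.}
\end{cases}
\end{equation}
For $\nu\in\N[\Ga]$, let $d_k=\sum_{i\in\Ga_k}\nu_i$, and let $W_\nu$ and $H_\nu$
be the corresponding group and Hecke algebra. A matching between words $w,w'$ of
weight $\nu$ has \emph{type} $\sigma=(\sigma_k)\in W_\nu$ if, for all $k$ and
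$a$, it sends the $a$-th $\Ga_k$-letter of $w$ to the $\sigma_k(a)$-th
$\Ga_k$-letter of $w'$. Let $\ang{w,w'}_\sigma$ be the sum of the values of the
matchings of type $\sigma$.

Set $\tN=\bigoplus_\nu H_\nu\otimes\Fr(\Ga)_\nu$. Since
$\ang{w,w'}_\sigma=\ang{w',w}_{\sigma^{-1}}$, each $\tN_\nu$ has a unique
symmetric form with
\[(T_\sigma w,w')=\ang{w,w'}_\sigma,\qquad (hx,y)=(x,h^*y).\]
We define $N=\bigoplus_\nu N_\nu$ to be the quotient of $\tN$ by the radical.

The space $\tN$ is an algebra under $(hw)(h'w')=(h\boxtimes h')ww'$, where
$\boxtimes$ is given by the standard embeddings
$H_d\otimes H_{d'}\subset H_{d+d'}$. It has the bar involution
$hw\mapsto\ov hw$. A \emph{monomial} is a product of gate letters and divided
powers of inner letters. Let $\intg{\tN}$ be the $\bbA$-span of all $T_\sigma w$
with $w$ a monomial, and let $\intg N$ be its image in $N$.

\subsection{Attaching tails}
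Enlarge $\Ga$ to a Cartan datum $\Ga\sqcup S$, where
$S=\{s_{k,a}\mid1\leq k\leq r,\ a\geq1\}$, by setting
\[s_{k,a}\cdot s_{k,a}=2c,\qquad s_{k,a}\cdot s_{k,a+1}=-c,\qquad
s_{k,1}\cdot i=-c\quad(i\in\Ga_k).\]
All other new products are zero. Any weight involves only finitely many nodes,
so \S\ref{ss:ordinary} applies to the algebra $\ff$ of this datum. When the gate
is understood we write $s_a$ for $s_{k,a}$.

Let $\ff S=\sum_{s\in S}\ff\theta_s$, and write $\equiv$ for congruence modulo
this left ideal. Its orthogonal complement is the subalgebra
$P=\bigcap_{s\in S}\ker e_s^\tau$, which is stable under every $e_i$. By Lemma
\ref{lem:ao}(1), $P\cong\ff/\ff S$. Let $\Lambda$ be a weight vanishing on the
coroots of $S$. Then $\ff/\ff S$ is the parabolic Verma module of highest weight
$\Lambda$, so $P$ is an integrable module for the quantum group of $S$. For
$s\in S$ and $x,y\in P$ we have
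\begin{gather}
F_sx=\theta_sx-v^{-s\cdot|x|}x\theta_s,\qquad
F_s(xy)=(F_sx)y+v^{-s\cdot|x|}x(F_sy),\label{eq:F}\\
E_sx=\frac{t^{-1}}{1-t^2}\,e_s(x)\qquad\text{if }s\cdot|x|=0.\label{eq:E}
\end{gather}
Indeed, the first expression in \eqref{eq:F} lies in $P$ and is congruent to
$\theta_sx$, and the Leibniz rule follows from it. Formula \eqref{eq:E} follows
from the identity $[E_s,x]=(K_s\bar e_s(x)-K_s^{-1}e_s(x))/(t-t^{-1})$ of
\cite[\S3.4]{Kas}, because $\bar e_s(x)$ is a multiple of $e_s^\tau(x)=0$. Since
$(F_sx,y)=(x,e_sy)$ on $P$, the operator $F_sE_s$ is self-adjoint on the weight
spaces where \eqref{eq:E} applies.

For $i\in\Ga_k$, define elements of $P$ by $x_{i,1}=\theta_i$ and
$x_{i,a+1}=F_{s_a}x_{i,a}$. We call $a$ the \emph{index} of $x_{i,a}$.

\begin{lem}\label{lem:roots}
Let $i\in\Ga_k$ and $s\in S$.
\begin{enumerate}
\item $s_b\cdot|x_{i,a}|=c(\delta_{b,a-1}-\delta_{b,a})$, and $F_sx_{i,a}=0$
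unless $s=s_a$.
\item The pairing of $x_{i,a}$ with the word $s_{a-1}\cdots s_1i$ is
$(1-t^2)^{a-1}$, and its pairing with every other word is zero. Hence
$e_s(x_{i,a})$ is $(1-t^2)x_{i,a-1}$ if $s=s_{a-1}$, and is zero otherwise.
\item $F_{s_a}^{(b)}x_{i,a}^{(h)}=x_{i,a}^{(h-b)}x_{i,a+1}^{(b)}$, where divided
powers are taken with respect to $t$, and negative ones are zero.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\theta_i$ is a highest weight vector which generates the
vector representation of the $k$-th tail.

For (2), use induction and
$x_{i,a+1}=\theta_{s_a}x_{i,a}-t\,x_{i,a}\theta_{s_a}$. Both products pair only
with words obtained by inserting $s_a$ into $s_{a-1}\cdots s_1i$. Their pairings
are proportional to $1$ and $t$ if $s_a$ is placed first, and to $t$ and $1$
otherwise.

For (3), write $x_a=x_{i,a}$. The Serre relation gives $x_2x_1=t^{-1}x_1x_2$.
Applying $F_{s_a}F_{s_{a+1}}$ for $a=1,2,\dots$ gives
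$x_{a+1}x_a=t^{-1}x_ax_{a+1}$ for all $a$. Then \eqref{eq:F} gives
$F_{s_a}x_a^{(h)}=x_a^{(h-1)}x_{a+1}$, and (3) follows by induction on $b$.
\end{proof}

For $\nu\in\N[\Ga]$, let $S_\nu=\{s_{k,a}\mid a<d_k\}$ and
$\hat\nu=\nu+\sum_{k}\sum_{a<d_k}(d_k-a)s_{k,a}$. Define a linear map
$\psi:\tN_\nu\to P_{\hat\nu}$ as follows. To obtain $\psi(T_\sigma w)$, replace
each inner letter $j$ of $w$ by $\theta_j$, and replace the $a$-th $\Ga_k$-letter
$i$ by $x_{i,\sigma_k(a)}$. Also let $\hat w$ be the word obtained from $w$ by
replacing the $a$-th $\Ga_k$-letter $i$ by the segment $s_{a-1}\cdots s_1i$.

\begin{prop}\label{prop:psi}
The map $\psi$ has the following properties.
\begin{enumerate}
\item It intertwines $T_a\in H_{d_k}$ with $F_sE_s-t$, where $s=s_{k,a}$.
\item $\psi(w)\equiv\hat w$ for every word $w$.
\item $(\psi x,\psi y)=\kappa_\nu\,(x,y)$, where
$\kappa_\nu=\prod_k(1-t^2)^{d_k(d_k-1)/2}$.
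\item $\psi(\intg{\tN}_\nu)$ is the orthogonal projection of
$\intg{\ff}_{\hat\nu}$ to $P$.
\end{enumerate}
Consequently $\psi$ induces an isomorphism $N_\nu\cong P_{\hat\nu}$.
\end{prop}

\begin{proof}
(1) Only the two factors with indices $a$ and $a+1$ in the $k$-th gate matter.
Denote the product by $[a,a+1]$ or $[a+1,a]$, according to their order. By
\eqref{eq:F}, \eqref{eq:E} and Lemma \ref{lem:roots},
\begin{gather*}
E_s[a,a+1]=[a,a],\qquad E_s[a+1,a]=t^{-1}[a,a],\\
F_s[a,a]=[a+1,a]+t[a,a+1].
\end{gather*}
So $F_sE_s-t$ sends $[a,a+1]$ to $[a+1,a]$, and sends $[a+1,a]$ to
$(t^{-1}-t)[a+1,a]+[a,a+1]$. This is the rule for computing $T_aT_\sigma$.

(2) Every word in the expansion of $x_{i,a}$, other than $s_{a-1}\cdots s_1i$,
ends in some $s_b$ with $b<a$. Let $y$ be the product of the factors of
$\psi(w)$ to the right of $x_{i,a}$. Its indices in this gate exceed $a$, so
$\theta_{s_b}y\equiv F_{s_b}y=0$. Hence
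$x_{i,a}y\equiv\theta_{s_{a-1}}\cdots\theta_{s_1}\theta_iy$. Since $\ff S$ is a
left ideal, (2) follows.

(3) By (1), (2) and self-adjointness, it suffices to compute
$(\psi(T_\sigma w),\hat w')$. The pairing of a product with a word is a sum over
all ways of distributing the letters of the word among the factors. By Lemma
\ref{lem:roots}(2), a factor $x_{i,a}$ must receive the subword
$s_{a-1}\cdots s_1i$. The letters of $\hat w'$ from one gate and its tail read
\[(i_1)(s_1i_2)(s_2s_1i_3)\cdots(s_{d-1}\cdots s_1i_d).\]
Here $s_{d-1}$ occurs once and is followed by exactly $d-1$ letters, so the
factor of index $d$ receives the last segment. By induction, the factor of index
$a$ receives the $a$-th segment. Thus the contributing distributions are the
matchings from $w$ to $w'$ of type $\sigma$, and each carries the scalar
$\kappa_\nu$.

The segments are contiguous in $\hat w'$, so a crossing of two factors $y,y'$
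contributes $v^{-|y|\cdot|y'|}$. Suppose $y,y'$ replace the letters $i,j$. By
Lemma \ref{lem:roots}(1), $|y|\cdot|y'|$ is $i\cdot j-c$ if $i$ and $j$ lie in
the same gate, and is $i\cdot j$ otherwise. This agrees with
\eqref{eq:chiGamma}.

(4) Let $P'$ be the $\bbA$-subalgebra of $P$ generated by the divided powers of
the $x_{i,a}$ and of the inner $\theta_j$. Iterating \eqref{eq:F} expresses
$F_s^{(b)}(xy)$ as a sum of terms $(F_s^{(b')}x)(F_s^{(b-b')}y)$ times powers of
$v$. By Lemma \ref{lem:roots}, $P'$ is therefore stable under all $F_s^{(b)}$.
Working from right to left, we see that $P'$ contains the projection of every
product of divided powers in $\ff$. In a product of generators of $P'$ of weight
$\hat\nu$, each index $1,\dots,d_k$ occurs exactly once in the $k$-th gate. Hence
$P'_{\hat\nu}=\psi(\intg{\tN}_\nu)$. The reverse inclusion is clear, since
$\psi(\intg{\tN}_\nu)\subset\intg{\ff}\cap P$.

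Finally, $\psi$ is surjective by (4). Its kernel is the radical by (3) and Lemma
\ref{lem:ao}(1).
\end{proof}

\subsection{The canonical basis of $N$}
By (F2), $\ff S$ is spanned by a subset of $\BB$. The remaining elements of
$\BB_{\hat\nu}$ project to a basis $B_\nu$ of $P_{\hat\nu}=N_\nu$. Let
$B=\bigcup_\nu B_\nu$ and $L=\cA B$.

\begin{thm}\label{thm:N}
The product and the bar involution descend to $N$, and the following hold.
\begin{enumerate}
\item $B$ is a bar-invariant, almost orthonormal $\bbA$-basis of $\intg N$.
\item $(N_\nu,B_\nu)$ is a based $H_\nu$-module. The coefficients of $b-b^\circ$
in the basis $B$ vanish at $v=0$ and at $v=\infty$.
\item If $\Ga$ is symmetric, the structure constants of $B$ lie in
$\N[t,t^{-1}]$.
\item The set $\pm B$ is stable under multiplication by gate letters on either
side, and under the linear map $\tau:T_\sigma w\mapsto T_{w_0\sigma w_0}\tau(w)$.
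\item Let $i$ be inner. Then $i^aN$ and $Ni^a$ are spanned by subsets of $B$. The
Kashiwara operators defined by left multiplication by $i$ and its adjoint commute
with the Hecke algebras. They preserve $L$, and they preserve $B\cup\{0\}$ modulo
$vL$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The bar involution of $\ff/\ff S$ fixes $\hat w$ and commutes with $F_sE_s$.
By Proposition \ref{prop:psi}(1),(2), it corresponds to the bar involution of
$\tN$. By Lemma \ref{lem:ao}(2), each element of $\BB\setminus\ff S$ is congruent
to its projection modulo $vL(\infty)$. Now (1) follows from (F1) and Proposition
\ref{prop:psi}(3),(4). We also see that $L_\nu=P_{\hat\nu}\cap L(\infty)$.

(2) Let $M=\bigoplus_{\mu\in\N[S_\nu]}P_{\nu+\mu}$, a module for
$\bigotimes_k\UU_t(\fsl_{d_k})$. By the proof of Proposition \ref{prop:psi}(4),
it is spanned by products of inner generators and of elements $x_{i,a}$, with
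$d_k$ factors from the $k$-th gate, all of index at most $d_k$. So $M$ is
finite-dimensional, its highest weights are shapes, and its zero weight space is
$P_{\hat\nu}$. If $\Lambda$ is large on the coroots of $\Ga$, then $M$ maps
isomorphically onto a sum of weight spaces of the simple integrable module
$V(\Lambda)$. Hence the canonical basis makes $M$ a based module.

The $T_a$ are self-adjoint, so distinct isotypic components of $N_\nu$ are
orthogonal. Thus $b-b^\circ$ is the orthogonal projection of $b$ to
$\bigoplus_{\mu>\la(b)}N_\nu[\mu]$. It lies in $vL$ by (C1) and Lemma
\ref{lem:ao}(2). It is bar-invariant, so its coefficients also vanish at
$v=\infty$.

(3) Suppose a product contains the index $a$ once in some gate, and does not
contain $a+1$ there. Then $F_{s_a}$ simply replaces $a$ by $a+1$. So for weights
$\nu,\nu'$ there is a word $u$ in $S$ which acts on $P_{\hat\nu'}$ by raising all
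indices in the $k$-th gate by $d_k=d_k(\nu)$. For $x\in\tN_\nu$ and
$y\in\tN_{\nu'}$ we get
\[\psi(xy)\equiv\psi(x)\,u\,\psi(y).\]
This shows that $\ker\psi$ is an ideal. Moreover $\theta_su\psi(y)\equiv0$ for
$s\in S_\nu$, so the right side depends only on the classes of $\psi(x)$ and
$\psi(y)$ modulo $\ff S$. For $x,y\in B$ we may therefore replace them by
elements of $\BB$, and (3) follows from (F4).

(4) Reversing words preserves the values of matchings and conjugates their types
by $w_0$. For a gate letter $i$, we have
$\ang{iw,iw'}_{1\times\sigma}=\ang{w,w'}_\sigma$, and similarly on the right. So
all the maps in question are isometric. They commute with the bar involution and
preserve $\intg N$. Now apply Lemma \ref{lem:ao}(3).

(5) Since $\theta_i$ commutes with all $\theta_s$, multiplication by $\theta_i$
on either side descends to $\ff/\ff S$. The first claim thus follows from (F2).
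Left multiplication by $\theta_i$ and its adjoint $e_i$ preserve $P$ and commute
with the Hecke algebras. On each weight space, the Kashiwara operators of $\ff$
are polynomials in these two operators \cite[\S3.2]{Kas}. The remaining claims
follow from (F1) and the proof of (1).
\end{proof}

Call $\Ga$ a \emph{link} if it is of finite type $A$, one of its end nodes is a
gate (the \emph{outgoing} gate), and the only other gate, if any, is the other
end node (the \emph{incoming} gate).

\begin{prop}\label{prop:link}
If $\Ga$ is a link, then $\intg N$ is spanned over $\bbA$ by the elements
$T_\sigma w$, where $w$ is a monomial and $\sigma$ is trivial at the outgoing
gate.
\end{prop}

\begin{proof}
Fix $\nu$, and truncate the tails beyond the support of $\hat\nu$. Number the
nodes of the resulting path $1,2,\dots$, so that the outgoing gate is $g$ and its
tail is $g+1,g+2,\dots$. Define root vectors by $\theta_{[a,a]}=\theta_a$ and
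either of the equivalent recursions
\[\theta_{[a,b+1]}=\theta_{b+1}\theta_{[a,b]}-t\,\theta_{[a,b]}\theta_{b+1},
\qquad
\theta_{[a-1,b]}=\theta_{[a,b]}\theta_{a-1}-t\,\theta_{a-1}\theta_{[a,b]}.\]
Order them first by $b$ and then by $a$. The ordered products of their divided
powers form a PBW basis of $\intg{\ff}$ over $\bbA$; see \cite{Lus1} and
\cite[\S41.1]{Lus2}.

Let $\ff'$ be the subalgebra generated by the $\theta_a$ with $a<g$. For
$a\leq g\leq b$, the vector $\theta_{[a,b]}$ is a sum of terms $u\,x_{g,b-g+1}u'$
with $u,u'\in\intg{\ff}'$. For $a>g$, the vector $\theta_{[a,b]}$ lies in
$\ff S$. It commutes with $\ff'$, and by Lemma \ref{lem:roots}(1) it commutes
with $\theta_{[g,b']}$ for $b'>b$. If a PBW element has factors of this second
kind, then the last one can be moved to the right end, and the element lies in
$\ff S$.

Let $d=\nu_g$. The other PBW elements of weight $\hat\nu$ are
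$\bbA$-combinations of products
\[u_0\,x_{g,1}\,u_1\,x_{g,2}\cdots x_{g,d}\,u_d,\]
where the $u_a$ are products of divided powers in $\ff'$. Project such a product
to $P$ from right to left, as in Proposition \ref{prop:psi}(4). The only
operators $F_s^{(b)}$ which occur belong to the incoming tail. They kill the
$x_{g,a}$, so these factors stay in increasing order. This proves the claim.
\end{proof}

\section{Amalgams and canonical bases}\label{sec:amalgam}

\subsection{Cutting the Dynkin diagram}

\begin{dfn}
An \emph{amalgam} is a pair $(\Ga^+,\Ga^-)$ of marked Cartan data with the same
number $r$ of gates, such that $\Ga^-$ has constant $1$ and each gate of $\Ga^-$
is a single node. We write $c$ for the constant of $\Ga^+$, and $t=v^c$.
\end{dfn}

Let $\chi^+,N^+,B^+$ be the objects attached to $\Ga^+$ in Section
\ref{sec:marked}. Let $\chi^-,N^-,B^-$ be those attached to $\Ga^-$, with
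$-t^{-1}$ substituted for $v$ and scalars extended to $\Q(v)$. The same Hecke
algebras act on $N^+$ and on $N^-$. Shapes of elements of $B^-$ are those defined
before the substitution.

Let $I$ be the disjoint union of $\Ga^+$ and the inner nodes of $\Ga^-$. We call
$i\in I$ \emph{isotropic} if it lies in a gate. A word $w$ in $I$ determines two
words $w^\pm$ in $\Ga^\pm$. To form $w^+$, delete the inner letters of $\Ga^-$.
To form $w^-$, delete the inner letters of $\Ga^+$ and replace each letter of
$\Ga_k^+$ by the node $\Ga_k^-$. We use the same notation for weights. Set
$\chi_{ij}=\chi^+_{i^+j^+}\chi^-_{i^-j^-}$, where a factor is $1$ if one of its
subscripts is empty.

\begin{example}\label{ex:classical}
Take a classical datum. Call $\ep_a$ \emph{positive} if $q_a=t$, and
\emph{negative} otherwise. Let $a_1<\dots<a_r$ be the indices $a$ with
$q_a\neq q_{a+1}$. Let $\Ga^+$ be the set of simple roots which involve a
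positive coordinate. Its $k$-th gate consists of the roots which involve both
$\ep_{a_k}$ and $\ep_{a_k+1}$. Define $i\cdot j$ to be
$c\sum_{\ep_a\text{ positive}}\alpha_{ia}\alpha_{ja}$, increased by $c$ when $i$
and $j$ lie in the same gate. Define $\Ga^-$ in the same way from the negative
coordinates, with $1$ in place of $c$. If the two roots
$\ep_{\ell-1}\pm\ep_\ell$ form a gate, we identify them in $\Ga^-$.

By \eqref{eq:chiGamma}, the matrix $\chi$ of this amalgam is \eqref{eq:chi}. The
maximal runs of coordinates of equal parity divide $\Ga^+\sqcup\Ga^-$ into
mutually orthogonal pieces $\Ga^{(0)},\dots,\Ga^{(r)}$. The two gates numbered
$k$ lie in $\Ga^{(k-1)}$ and $\Ga^{(k)}$. For $k<r$, the piece $\Ga^{(k)}$ is a
link with outgoing gate $k+1$. The last piece is an ordinary diagram of type
$A$, $B$, $C$ or $D$.
\end{example}

\begin{example}\label{ex:general}
Let $(\alpha_i,\alpha_j)$ be a symmetric integer matrix with even diagonal, such
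that $2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)\in\Z_{\leq0}$ whenever $j\neq i$
and $(\alpha_i,\alpha_i)\neq0$. Declare $i$ odd exactly when it is isotropic.
Take $v=t=q$ and $\Ga^\pm=\{i\mid\pm(\alpha_i,\alpha_i)\geq0\}$, and make each
isotropic node a gate. In $\Ga^\pm$, put $i\cdot i=\pm(\alpha_i,\alpha_i)$ for
inner $i$, and $i\cdot j=\min(\pm(\alpha_i,\alpha_j),0)$ for $i\neq j$. Then
$\chi$ agrees with $\chi^s$ up to off-diagonal signs. By Lemma \ref{lem:signs},
we may again take $\Um=\ff(\chi)$.
\end{example}

\subsection{The glued algebra}
For an amalgam, set
\[G=\bigoplus_{\nu\in\N[I]}N^+_{\nu^+}\otimes_HN^-_{\nu^-},\qquad
H=H_{\nu^+}=H_{\nu^-}.\]
This is an algebra under componentwise multiplication, because
$(hx)(h'x')=(h\boxtimes h')(xx')$ in $N^\pm$. The bar involutions and the maps
$\tau$ of the two factors descend to $G$. They are compatible with the
homomorphism
\[\phi:\Fr(I)\to G,\qquad\phi(w)=w^+\otimes w^-.\]
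Let $\tB$ be the set of all $b\otimes b'\in G$ with $b\in B^+_{\nu^+}$ and
$b'\in B^-_{\nu^-}$ for some $\nu$. Put $\intg G=\bbA\tB$ and $\cL=\cA\tB$.

\begin{thm}\label{thm:basis}
The set $\cB=\tB\setminus v\cL$ is a basis of $G$ and an $\cA$-basis of $\cL$.
Moreover,
\begin{equation}\label{eq:B}
\cB=\{b\otimes b'\mid\la(b)=\la(b')^\top\}\setminus\{0\}
=\{b^\circ\otimes b'^\circ\}\setminus\{0\}.
\end{equation}
Its elements are indexed by the pairs of cells of transposed shapes.
\end{thm}

\begin{proof}
By Theorem \ref{thm:N}(2) and Proposition \ref{prop:cells}, the last two sets in
\eqref{eq:B} are equal and form a basis $\cB'$ of $G$, indexed as claimed. The
coefficients of $b-b^\circ$ and of $b'-b'^\circ$ lie in $v\cA$. For $b'$, this
uses their vanishing at infinity before the substitution. Hence the projected
bases span the same $\cA$-lattices as $B^+$ and $B^-$. It follows that
$\cL=\cA\cB'$, and that $b\otimes b'-b^\circ\otimes b'^\circ\in v\cL$. If the
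shapes are not transposed, then $b^\circ\otimes b'^\circ=0$, and so
$b\otimes b'\in v\cL$. Otherwise $b\otimes b'\in\cB'\cup\{0\}$. Thus $\cB=\cB'$.
\end{proof}

\begin{rmk}\label{rmk:choice}
In type $A$, changing the choice of $t$ exchanges the two factors of $G$. By
\eqref{eq:B}, this does not change $\cB$.
\end{rmk}

\subsection{Comparison to $\Um$}

\begin{prop}\label{prop:form}
The algebra $G$ has a nondegenerate symmetric form such that
$(\phi w,\phi w')=(w,w')$. Hence $\ff(\chi)$ is a quotient of the image of
$\phi$. If $\phi$ is surjective, it induces an isomorphism $\ff(\chi)\cong G$.
\end{prop}

\begin{proof}
Give $N^+_{\nu^+}\otimes N^-_{\nu^-}$ the product form, which is nondegenerate.
The operator $\Omega$ is self-adjoint. By Lemma \ref{lem:casimir}, the form
$(\Omega x,y)$ descends to a nondegenerate symmetric form on $G_\nu$. With this
form,
\[(\phi w,\phi w')=\sum_{\sigma}\ang{w^+,w'^+}_\sigma\ang{w^-,w'^-}_\sigma.\]
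A matching from $w$ to $w'$ is the same thing as a pair of matchings
$w^\pm\to w'^\pm$ of equal type, and its value is the product of their values. So
the sum is $(w,w')$.
\end{proof}

\begin{thm}\label{thm:iso}
For a classical datum, $\phi$ induces an isomorphism $\Um\cong G$ which carries
$\intg{\Um}$ onto $\intg G$.
\end{thm}

\begin{proof}
By (F3), each of $N^\pm$ is the tensor product of the algebras $N^{(k)}$ of its
pieces $\Ga^{(k)}$. So $\intg G$ is spanned by tensors
$x_0\otimes\dots\otimes x_r$ with $x_k\in\intg N^{(k)}$, and the Hecke algebra of
the $k$-th gate can be moved between $x_{k-1}$ and $x_k$.

The last piece has at most one gate. By definition, $x_r$ is an
$\bbA$-combination of elements $T_\sigma w_r$, with $w_r$ a monomial and
$\sigma\in\fS_{d_r}$. Move $T_\sigma$ to $x_{r-1}$. By Proposition
\ref{prop:link}, the new factor in position $r-1$ is an $\bbA$-combination of
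elements $T_{\sigma'}w_{r-1}$ with $\sigma'\in\fS_{d_{r-1}}$. Continue in this
way. Since $\Ga^{(0)}$ has no incoming gate, we find that $\intg G$ is spanned by
tensors of monomials $w_0\otimes\dots\otimes w_r$.

Consecutive monomials have the same number of letters in their common gate, and
the pieces form a chain. We can therefore interleave them, one after another,
into a monomial in $I$ whose image is this tensor. Hence the images of monomials
span $\intg G$, and Proposition \ref{prop:form} applies.
\end{proof}

Theorems \ref{thm:basis} and \ref{thm:iso} and Proposition \ref{prop:form}
together prove Theorem B.

\begin{proof}[Proof of Theorem C]
A classical datum is definite exactly when all coordinates have the same parity,
except possibly the first one and, in type $A$, the last one. For such a datum
(with the appropriate $t$ in type $A$), and for a definite datum as in Example
\ref{ex:general}, $\Ga^-$ consists of mutually orthogonal gate nodes.

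By Proposition \ref{prop:link} and Theorem \ref{thm:N}(3),(4), each weight space
of $N^-$ is then a line, and its canonical basis element is a word $z$. Each
$T_a$ acts on $z$ by $(T_az,z)=-t$, and the shape of $z$ consists of single rows.
So $T_\sigma w\otimes z=(-t)^{l(\sigma)}w\otimes z$, and $\intg G$ is spanned by
images of monomials. By Proposition \ref{prop:form}, $\Um=G$ and
$\intg{\Um}=\intg G$.

The shape $\la(z)^\top$ is the minimal one. By Proposition \ref{prop:cells}(1),
$\tB\subset\cB\cup\{0\}$, and so $\cB$ is an $\bbA$-basis of $\intg{\Um}$. If $b$
and $b_1$ have minimal shape, then $T_a$ acts on $b^\circ$ by $-t$. Therefore
\[(b\otimes z,b_1\otimes z)=\sum_{\sigma}t^{2l(\sigma)}(b^\circ,b_1^\circ)
\in\delta_{bb_1}+v\cA.\]
Finally, $x\mapsto x\otimes z$ is a surjective algebra homomorphism $N^+\to\Um$
which sends $B^+$ into $\cB\cup\{0\}$. The remaining statements thus follow from
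Theorem \ref{thm:N}(3)--(5).
\end{proof}

\subsection{Some further properties of $\cB$}
We define Kashiwara operators on $\Um$ as follows. If $i$ is isotropic, let
$\tf_iu=F_iu$. Otherwise write $u=\sum_aF_i^{(a)}u_a$, where $e_i(u_a)=0$ if
$i\in\Ga^+$ and $\bar e_i(u_a)=0$ if $i\in\Ga^-$. Then set
\[\tf_iu=\sum_aF_i^{(a+1)}u_a,\qquad\te_iu=\sum_{a\geq1}F_i^{(a-1)}u_a.\]

\begin{proof}[Proof of Theorem A]
We identify $\Um$ with $G$ by Theorem \ref{thm:iso}.

(1) The elements of $\tB$ are bar-invariant and lie in $\intg{\Um}$. By Theorem
\ref{thm:N}(4), $\tau$ preserves $\pm\tB$. Hence it preserves $\cL$ and $\pm\cB$.

(3) Suppose $i$ is an inner node of $\Ga^+$. By Theorem \ref{thm:N}(5), the Hecke
submodule $i^aN^+$ is spanned by a subset of $B^+$. It contains the corresponding
projections $b^\circ$, so by a dimension count it is spanned by them. Hence
$F_i^a\Um$ is spanned by elements $b^\circ\otimes b'^\circ\in\cB\cup\{0\}$.

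Next, let $b\otimes b'\in\cB$, with $\la(b)=\la(b')^\top$. Multiplication by
$i^{(a)}$ is $H$-linear, so by (C1) the element $i^{(a)}b$ is an
$\bbA$-combination of elements $b_1\in B^+$ with $\la(b_1)\geq\la(b)$. If the
inequality is strict, then $b_1\otimes b'=0$ by Proposition \ref{prop:cells}(1).
Otherwise $b_1\otimes b'\in\cB\cup\{0\}$. In types $A$ and $D$, the coefficients
are positive by Theorem \ref{thm:N}(3). The same arguments apply to right
multiplication, and to inner nodes of $\Ga^-$.

(4) If $i$ is isotropic, then $F_i\tB\subset\pm\tB$ by Theorem \ref{thm:N}(4),
and $\tB\subset\cB\cup v\cL$. If $i$ is inner in $\Ga^+$, then left
multiplication by $i$ commutes with $\Omega$. So $e_i$ acts on $G$ through the
first factor, and the same holds for $\te_i$ and $\tf_i$. By Theorem
\ref{thm:N}(5), they map $\tB$ into $(\tB\cup\{0\})+v\cL$. If $i$ is inner in
$\Ga^-$, they act through the second factor, by the bar conjugates of the
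operators in Theorem \ref{thm:N}(5). Bar conjugation exchanges the points
$-t^{-1}=0$ and $v=0$, so the same conclusion holds.

(2) By (F3), $N_\nu^\pm$ and $B_\nu^\pm$ depend only on the nodes occurring in
$\nu$. So $\cB\cap\Um_J$ is the basis attached to the restriction of the amalgam
to $J$, with empty gates omitted. This restriction is the orthogonal union of the
amalgams of the general linear and orthosymplectic factors of the Levi
subalgebra. (In type $B$, the form on a general linear factor is rescaled by $c$,
which only extends scalars.) By (F3), \eqref{eq:B} and Remark \ref{rmk:choice},
its basis is the product of the canonical bases of these factors. If $J$ has no
isotropic root, there are no gates, and $B^\pm$ are Lusztig--Kashiwara bases by
definition.

For standard $\gl(m|1)$, take $t=q$, so that $\chi=\chi^s$. The basis of
\cite{Cla} is bar-invariant, integral and almost orthonormal. By Theorem C and
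Lemma \ref{lem:ao}(3), it lies in $\pm\cB$. Each of its elements is congruent
modulo $q\cL$ to some $\tf_{i_1}\cdots\tf_{i_h}1$. In type $A$ no signs arise in
the proof of (4), by Theorem \ref{thm:N}(3). Hence the two bases are equal.
\end{proof}

\section{Examples}\label{sec:examples}

We abbreviate products of the $F_i$ by words, and put $[2]=t+t^{-1}$.

\subsection{An isotropic node with two neighbors}\label{ss:rank3}
Take a datum of type $A$ with nodes $1,2,3$, where $2$ is isotropic and the other
nodes have any parity. Choose $t=q_2$, and consider the weight
$\nu=\alpha_1+2\alpha_2+\alpha_3$. The Hecke algebra is $H_2$, with generator
$T$. By Proposition \ref{prop:link}, the piece of $N^+$ on the nodes $1,2$ is
spanned in this weight by $122$, $212$ and $221$. These words are almost
orthonormal, so they form its canonical basis. Pairing with them gives
\[T(122)=t^{-1}122,\qquad T(221)=t^{-1}221,\qquad(T+t)\,212=122+221.\]
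Thus $122$ and $221$ have shape $(2)$, and $212$ has shape $(1,1)$. The same
holds on the nodes $2,3$, where $(T-t^{-1})\,232=322+223$. Matching transposed
shapes gives
\[\cB_\nu=\{1232,\ 2321,\ 3212,\ 2123\}.\]
The only other nonzero element of $\tB_\nu$ is $212\otimes232=2132$. Moving $T$
across this tensor gives
\begin{equation}\label{eq:serre}
[2]\,2132=1232+2321-3212-2123.
\end{equation}
So the higher Serre relation is a consequence of the gluing, and it shows
directly that $2132\in v\cL$.

\begin{prop}\label{prop:sharp}
Suppose a datum of type $A$ has an isotropic node $j$ which is not an end node.
Let $X$ be a homogeneous basis of $\Um$ such that $F_{j\pm1}\Um$ and
$\Um F_{j\pm1}$ are spanned by subsets of $X$. Then $F_j\Um$ is not spanned by a
subset of $X$, and $X$ is not an $\bbA$-basis of $\intg{\Um}$.
\end{prop}

\begin{proof}
Relabel $j-1,j,j+1$ as $1,2,3$. Since $F_2^2=0$, the four given subspaces meet
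$\Um_\nu$ in the lines through the four elements of $\cB_\nu$. So $X_\nu$
consists of multiples of these elements. The space $(F_2\Um)_\nu$ is spanned by
$2123$, $2321$ and $2132$, so it is a proper subspace. By \eqref{eq:serre}, it
contains a vector involving all four basis elements. This proves the first claim.

If $X$ were an $\bbA$-basis, \eqref{eq:serre} would give
$1232/[2]\in\intg{\Um}$. But $\intg{\Um}_\nu$ is spanned by words, so the form
takes values in $\bbA$ on it. This is a contradiction, since
$(1232,1232)=1-t^{-2}$ is not divisible by $[2]$.
\end{proof}

\subsection{Canonical bases when all nodes are isotropic}
For $\gl(2|1)$ with two isotropic nodes, the datum is definite. Every word lies
in $\tB\subset\cB\cup\{0\}$, so $\cB$ is the set of alternating words. This is
the basis proposed in \cite[\S5.3]{Cla}.

Now take $\gl(2|2)$ with three isotropic nodes, and let
$R=\{\emptyset,1,3,13\}$. We claim that
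\[\cB=R\cup\{u\,2\,(12)^a(32)^b\,u'\mid u,u'\in R,\ a,b\geq0\}.\]
As in the proof of Theorem C, the nonzero products of canonical basis elements
form a basis of $N^{(0)}\otimes_HN^{(1)}$. This space is spanned by words, and
words are such products, so all these basis elements are words. The same holds
for $N^{(2)}\otimes_HN^{(3)}$. Hence the nonzero elements of $\tB$ are exactly
the nonzero words.

By \eqref{eq:serre}, any word containing $2132$ lies in $v\cL$, and
$21232=23212$. Together with $F_i^2=0$ and $13=31$, this shows that $\cB$ is
contained in the displayed list. By the PBW theorem \cite{Yam}, the character of
$\Um$ is
\begin{multline*}
\frac{(1+y_1)(1+y_2)(1+y_3)(1+y_1y_2y_3)}{(1-y_1y_2)(1-y_2y_3)}\\
=(1+y_1)(1+y_3)+\frac{y_2(1+y_1)^2(1+y_3)^2}{(1-y_1y_2)(1-y_2y_3)}.
\end{multline*}
The right side enumerates the list, which proves the claim.

\subsection{The triangle for $\osp(4|2)$}
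Take the datum of type $D$ with $\ell=3$ in which only $\ep_2$ is odd. All three
nodes are isotropic, and the gates of $\Ga^+$ are $\{1\}$ and $\{2,3\}$. Consider
$\nu=\alpha_1+\alpha_2+\alpha_3$. In this weight, the canonical basis of the last
piece consists of $23$ and $32$, of shape $(1,1)$, and
\[z=(T+t)\,23=(T+t)\,32\equiv\theta_{s_1}\theta_2\theta_3,\]
of shape $(2)$. Let $g$ be the common image of $2$ and $3$ in $\Ga^-$. The middle
piece has the basis $1gg$, $g1g$, $gg1$ described in \S\ref{ss:rank3}. Hence
$\cB_\nu$ consists of the words $123$, $132$, $231$, $321$ and the element
\[z\otimes g1g=[2]\,213+123+231=[2]\,312+132+321.\]
The equality of the last two expressions is the higher Serre relation of this
diagram.

\end{document}
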